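\documentclass[a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}

\newenvironment{Proof}{\par\medskip\noindent{\em Proof.}\rm}
{\hfill$\square$\par\medbreak}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sV}{\mathsf{V}}
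\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}
\title{Ree groups of type $G_2$ as Galois groups over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that infinitely many of the simple Ree groups ${}^2G_2(3^a)$
are Galois groups over $\Q$. The exponent $a$ can be made divisible by
any given odd number, and the fields are ramified at no more than two
finite primes.
\end{abstract}

\section{Introduction}

Let $a\geq 3$ be an odd integer, and let $k$ be an algebraic closure of
$\F_3$. The algebraic group $G_2$ over $k$ has a special isogeny, which
exchanges the long and the short root subgroups and whose square is the
Frobenius map. The Ree group ${}^2G_2(3^a)$ is the group of fixed
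points of the $a$-th power of this isogeny. It has the following
properties (see \cite{Ree}, \cite{GLS}):
\begin{enumerate}
\item it is simple, of order $3^{3a}(3^{3a}+1)(3^a-1)$;
\item its Schur multiplier is trivial; and
\item each of its automorphisms is the product of an inner automorphism
and a field automorphism.
\end{enumerate}
For this family, the inverse Galois problem reads as follows.

\begin{conjecture}\label{conj}
For every odd $a\geq 3$, the group ${}^2G_2(3^a)$ is a quotient of
$G_\Q=\mathrm{Gal}(\overline\Q/\Q)$.
\end{conjecture}

We know of no value of $a$ for which this is proved in the literature.
The untwisted groups are better understood. Feit, Fong and Thompson
obtained $G_2(p)$ for all primes $p\geq5$ by rigidity (see \cite{MM}).
Building on work of Wiese \cite{Wiese}, Khare, Larsen and Savin
\cite{KLS} used automorphic forms to obtain $G_2(\ell^a)$ for every
prime $\ell$ and infinitely many $a$. When $\ell=3$ their construction
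gives either $G_2(3^a)$ or a Ree group, and they remove the ambiguity
by making $a$ even, which excludes the Ree groups.

The ambiguity cannot be removed in the other direction by the same
means. Prescribing ramification forces a Galois group to contain
certain elements, whereas ${}^2G_2(3^a)$ is the smaller of the two
candidates. What one needs is a mod $3$ system of Hecke eigenvalues
which is fixed by an odd power of the special isogeny, and this isogeny
does not exist in characteristic zero.

We construct such systems, and deduce our main result:

\begin{theorem}\label{main}
Let $t\equiv 7\pmod{12}$ be a sufficiently large prime. For every $q$
in a set of primes of positive density, there is a Galois extension
$L/\Q$ such that
\begin{enumerate}
\item $\mathrm{Gal}(L/\Q)\cong{}^2G_2(3^a)$ for some odd $a\geq3$; and
\item $L$ is unramified outside $\{3,q,\infty\}$, and its inertia
groups at $q$ have order~$t$.
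\end{enumerate}
In particular, infinitely many of the groups ${}^2G_2(3^a)$ are Galois
groups over $\Q$.
\end{theorem}

\begin{remark}
This proves Conjecture~\ref{conj} for infinitely many $a$, and for some
multiple of each odd number (Corollary~\ref{cor}), but not for every
$a$.
\end{remark}

The proof rests on a parity argument. Mod $3$ forms on the compact
group $G_2$ can be transferred to $\Spin(8)$ in two ways. One is Smith
theory for the triality automorphism, following Treumann and Venkatesh
\cite{TV}. The other is twisted endoscopy for the same automorphism
(see \cite{KS} for the general theory, and \cite{Gan} for another use
of the triality case). Each computes the trace of triality on a
generalized Hecke eigenspace as a multiplicity on $G_2$, and the two
answers differ by the special isogeny. So the isogeny preserves
multiplicities. It is essential that this is an equality of integers
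and not a congruence modulo $3$: on a space of odd dimension, it
produces an orbit of odd length. The image of the resulting Galois
representation is then determined as in \cite{KLS}, using the theorem
of Larsen and Pink \cite{LP} and an auxiliary prime of the kind
introduced by Khare and Wintenberger \cite{KW}.

\section{Mod $3$ forms on $G_2$ and $\Spin(8)$}

Let $\mathbb{O}$ be Coxeter's maximal order in the definite octonions.
As a quadratic lattice it is $E_8$. Put
$$H=\Aut(\mathbb{O}),\qquad G=\Spin(\mathbb{O}),\qquad
G'=SO(\mathbb{O}).$$
These are semisimple group schemes over $\Z$ whose groups of real
points are compact. The triality automorphism $\theta$ of $G$ has order
$3$ and fixed group $H$. We write $G\theta$ for the corresponding coset
in $G\rtimes\langle\theta\rangle$. Over each $\Z_r$ the three groups
are split and $\theta$ preserves a pinning.

All three groups have class number one (see \cite{GrossZ}). The group
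$H(\Z)$ has order $12096=2^6\cdot3^3\cdot7$. We have
$G(\Z)=2^2\cdot O_8^+(2)$, which maps onto $G'(\Z)=2\cdot O_8^+(2)$ and
onto the simple group $G(\F_2)=O_8^+(2)$.

We fix an isomorphism $\C\cong\overline\Q_3$ and take $k$ to be the
residue field of $\overline\Q_3$. We denote by $\cO$ the ring of
integers of a finite extension of $\Q_3$, enlarged whenever necessary,
and by $\fm$ its maximal ideal.

\subsection{}

We first set up notation and state the equality of multiplicities. Let
$T_0$ be the maximal torus in the pinning of the split form of $G$, and
let $S_0=T_0^\theta$. The cocharacter lattice $X$ of $T_0$ has a basis
of simple coroots $\alpha_0,\dots,\alpha_3$, where $\theta$ fixes
$\alpha_0$ and permutes the others. The cocharacter lattice
$\Lambda=X^\theta$ of $S_0$ has as a basis the short coroot
$\beta=\alpha_0$ and the long coroot
$\beta'=\alpha_1+\alpha_2+\alpha_3$. The Weyl group $W_H=W_G^\theta$ is
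generated by $s_0$ and $s_1s_2s_3$, where $s_i$ is the reflection in
$\alpha_i$. Define
$$\nu:X\longrightarrow\Lambda,\qquad \nu(\alpha_0)=\beta',\quad
\nu(\alpha_1)=\nu(\alpha_2)=\nu(\alpha_3)=\beta .$$
This map identifies $X/(1-\theta)X$ with $\Lambda$, and it intertwines
each of the two generators of $W_H$ with the other. Put
$\tau=\nu|_\Lambda$. Then $\tau\beta=\beta'$ and $\tau\beta'=3\beta$,
so that
\begin{equation}\label{lattice}
\tau^2=3,\qquad 1+\theta+\theta^2=\tau\nu .
\end{equation}
The map $\tau$ is the effect of the special isogeny on a maximal torus.

One may identify $\Lambda$ with $\Z[\zeta]$, where
$\zeta=e^{2\pi i/6}$, so that $\beta=1$ and $\beta'=\zeta^2(1+\zeta)$.
Then $W_H$ is generated by $\zeta$ and complex conjugation, the Coxeter
element $w=s_0s_1s_2s_3$ acts as $\zeta^{\pm1}$, and
$\tau(z)=\beta'\bar z$. Hence
\begin{equation}\label{coxeter}
\tau\in W_H\cdot(1+w),\qquad\text{and $1-w$ is invertible on }\Lambda .
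\end{equation}

Throughout this section we work with a prime $q$ subject to the
following:
\begin{assumption}\label{ass}
$q\equiv1\pmod{21}$ and $q\equiv5\pmod 8$.
\end{assumption}
For $J=H$, $G$ or $G'$, let $K_J(q)$ be the kernel of
$J(\widehat\Z)\to J(\F_q)$, and let $P_J$ be the module of $\cO$-valued
functions on the finite set
$$Y_J=J(\Q)\backslash J(\A_f)/K_J(q)=J(\Z)\backslash J(\F_q).$$
These are algebraic modular forms in the sense of \cite{GrossAMF}. Note
that $J(\Z)$ injects into $J(\F_q)$. The module $P_J$ has commuting
actions of $J(\F_q)$ and of the spherical Hecke algebra $\cH_J$ at the
primes $r\nmid 6q$, with coefficients in $\cO$. In all three cases half
the sum of the positive roots is a character, so the normalized Satake
isomorphism $f\mapsto\hat f$ is defined over $\cO$.

By a \emph{system} for $J$ we mean an $\cO$-algebra homomorphism
$\cH_J\to k$. Thus a system $\xi$ for $H$ is a collection of
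homomorphisms $\xi_r:\Lambda\to k^\times$, for $r\nmid6q$, each taken
up to $W_H$; and similarly for $G$ and $G'$. The module $P_J$ is the
direct sum of its localizations $P_{J,\xi}$, almost all of which are
zero. For a system $\xi$ for $H$ we put
$$\tau\xi=(\xi_r\circ\tau)_r,\qquad \iota\xi=(\xi_r\circ\nu)_r .$$
The first is a system for $H$, and the second is a $\theta$-invariant
system for $G$. We have $\iota\xi=\xi\circ b$, where
$b:\cH_G\to\cH_H$ is induced by $\nu$.

\begin{lemma}\label{inj}
The map $\xi\mapsto\tau\xi$ is bijective, and the map
$\xi\mapsto\iota\xi$ is injective.
\end{lemma}
\begin{Proof}
The first assertion holds because $\tau^2=3$ and cubing is bijective on
$k^\times$. The map $\iota$ sends a semisimple class in $G_2(k)$ to its
image in the adjoint group of type $D_4$. Let $x,x'$ be semisimple
elements of $G_2(k)=\Spin_8(k)^\theta$ with conjugate images. The set
of central $z\in\Spin_8(k)$ such that $x$ is conjugate to $zx'$ is a
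$\theta$-stable coset of a subgroup of $(\Z/2)^2$. So it contains
$z\,\theta(z)\,\theta^2(z)=1$. Therefore $x$ and $x'$ have the same
eigenvalues in the $8$-dimensional representation, whose weights
restrict to $0,0$ and the six elements $\zeta^i\in\Lambda$. The first
two elementary symmetric functions of these six elements generate the
ring $\Z[\Lambda]^{W_H}$, so $x$ and $x'$ are conjugate in $G_2(k)$.
\end{Proof}

Write $\sG=G(\F_q)$ and $\sH=H(\F_q)$. Let $S$ be a maximal torus of
$H_{\F_q}$ of type $w$. The group $\sS=S(\F_q)$ is cyclic of order
$q^2-q+1$. By Assumption~\ref{ass} this number is prime to $42$, to
$q^2-1$ and to $q^3-1$. Every $x\neq1$ in $\sS$ is regular. Indeed, if
a root is trivial on $x$ then so are its six Frobenius conjugates, and
these span a sublattice of index $1$ or $3$.

The rational Weyl group of $S$ is $\langle w\rangle$. It acts on $\sS$
by the powers of $x\mapsto x^q$, and so it permutes the non-trivial
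characters $\chi$ of $\sS$ freely. By \cite{DL}, the Deligne--Lusztig
character $\sigma_\chi=R_S^H(\chi)$ of such a $\chi$ is irreducible, of
degree $(q^2-1)(q^6-1)/(q^2-q+1)$. Its values on unipotent elements do
not depend on $\chi$, we have
\begin{equation}\label{sigma}
\sigma_\chi(x)=\sum_{i=0}^5\chi(x^{q^i})\qquad(1\neq x\in\sS),
\end{equation}
and it vanishes on all other conjugacy classes. In particular it is
real valued and vanishes on elements of order divisible by $3$, and
$\sigma_{\chi^q}=\sigma_\chi$. Let
$$m_\chi(\xi)=\text{the multiplicity of $\sigma_\chi$ in }
P_{H,\xi}\otimes\C .$$

\begin{lemma}\label{odd}
The sum $\sum_\xi m_\chi(\xi)$ is odd, and it is the same for all
$\chi\neq1$.
\end{lemma}
\begin{Proof}
The sum is the average of $\sigma_\chi$ over $H(\Z)$. As $12096$ is
prime to $q(q^2-q+1)$, only the identity contributes, and we get
$$\frac{(q^2-1)(q^6-1)}{2^6\cdot3^3\cdot7\cdot(q^2-q+1)} .$$
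Since $q\equiv5\pmod 8$, each factor in the numerator is exactly
divisible by $2^3$.
\end{Proof}

The rest of this section is devoted to the following result.

\begin{theorem}\label{sym}
Let $\chi$ be a character of $\sS$ which is neither trivial nor
faithful. Then for every system $\xi$ for $H$,
$$m_{\chi^{q+1}}(\tau\xi)=m_\chi(\xi).$$
\end{theorem}

\subsection{}

Here we compute the trace of triality by Smith theory. We begin by
attaching to $\chi\ne1$ a character of
$\sG\rtimes\langle\theta\rangle$.

The centralizer $T$ of $S$ in $G_{\F_q}$ is a maximal torus of type
$w$. Put $V=(1-\theta)T$. The element $w$ acts as $-1$ on the
differences $\alpha_i-\alpha_j$ with $i,j\geq1$, so $\sV=V(\F_q)$ has
order $(q+1)^2$. Hence $\sT=T(\F_q)$ is equal to $\sS\times\sV$, and
$1-\theta$ is bijective on $\sV$. Extend $\chi$ to
$\sT\rtimes\langle\theta\rangle$ by making it trivial on $\sV$ and on
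$\theta$. As $w$ is also a Coxeter element of $W_G$, its centralizer
there is $\langle w\rangle$. So $\chi$ is in general position for $G$,
and $\Sigma_\chi=R_T^G(\chi)$ is irreducible. It is real valued because
$w^3=-1$. Let $\Phi_\chi$ be the Deligne--Lusztig induction of $\chi$
from $T\rtimes\langle\theta\rangle$ to $G\rtimes\langle\theta\rangle$,
as defined by Digne and Michel in \cite[\S2]{DM}. It is a virtual
character whose restriction to $\sG$ is $\Sigma_\chi$.

\begin{lemma}\label{Phi}
The character $\Phi_\chi$ is irreducible. If $h\in\sH$ has order prime
to~$3$, then $\Phi_\chi(h\theta)=\sigma_\chi(h)$. On the elements of
$\sG\theta$ which are not conjugate to such an $h\theta$, the character
$\Phi_\chi$ vanishes.
\end{lemma}
\begin{Proof}
Let $su$ be the Jordan decomposition of an element of $\sG\theta$. The
centralizer $C_G(s)$ is connected because $G$ is simply connected. The
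character formula \cite[Proposition~2.6]{DM} reads
$$\Phi_\chi(su)=\frac{|\sS|}{|\sT|\,|C_\sG(s)|}
\sum_{\substack{g\in\sG\\ g^{-1}sg\in\sT\theta}}
Q^{C_G(s)}_{gSg^{-1}}(u)\,\chi(g^{-1}sg),$$
where $Q$ denotes a Green function. Every element of $\sT\theta$ is
conjugate under $\sV$ to some $x\theta$ with $x\in\sS$, and the
$3$-part of $x\theta$ is $\theta$. So the sum is empty unless the
$3$-part of $su$ is conjugate to $\theta$. This is the last assertion.

Now let $su=h\theta$, so that $s=h_s\theta$ and $C_G(s)=C_H(h_s)$.
Comparing $3$-parts, we see that the $g$ in the sum are the products
$g_1v$ with $v\in\sV$, $g_1\in\sH$ and $g_1^{-1}h_sg_1\in\sS$. This
decomposition is unique, and the summand does not depend on $v$. What
remains is the usual formula for $R_S^H(\chi)(h)$.

It follows that the mean of $|\Phi_\chi|^2$ over $\sG\theta$ is
$\langle\sigma_\chi,\sigma_\chi\rangle=1$. The same holds over
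$\sG\theta^{-1}$ and over $\sG$. So $\Phi_\chi$ has norm one and
positive degree.
\end{Proof}

Let $\xi$ be a system for $H$. The group
$\sG\rtimes\langle\theta\rangle$ acts on $P_{G,\iota\xi}$, and we put
$$\widetilde m_\chi(\xi)=\frac1{|\sG|}\sum_{\delta\in\sG\theta}
\Phi_\chi(\delta)\,\tr(\delta\mid P_{G,\iota\xi}).$$
This is the trace of $\theta$ on the space of $\sG$-invariants in
$\Phi_\chi\otimes P_{G,\iota\xi}$. In particular, if it is not zero
then $\Sigma_\chi$ occurs in $P_{G,\iota\xi}\otimes\C$.

\begin{lemma}\label{fixed}
The set of fixed points of $\theta$ on $Y_G$ is $Y_H$. For a prime
$r\neq3$, the set of fixed points of $\theta$ on $G(\Q_r)/G(\Z_r)$ is
$H(\Q_r)/H(\Z_r)$.
\end{lemma}
\begin{Proof}
Over an algebraically closed field of characteristic different from
$3$, the elements of order $3$ in $G\theta$ form two conjugacy classes.
Their fixed spaces in the Lie algebra have dimensions $14$ and $8$.
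Call the elements of the first class \emph{standard}. As $H$ is
connected, Lang's theorem shows that a standard element of
$G(\F_r)\theta$ is conjugate to $\theta$ under $G(\F_r)$.

For an element of order $3$ in $G(\Z_r)\theta$ or $G(\Z)\theta$, the
dimension of the fixed space is the same in all fibres of
characteristic different from $3$. The surjections
$G(\Z_r)\to G(\F_r)$ and $G(\Z)\to G(\F_2)$ have kernels of order prime
to $3$. By Sylow's theorem, a standard element of $G(\Z_r)\theta$,
respectively $G(\Z)\theta$, is therefore conjugate to $\theta$ under
$G(\Z_r)$, respectively $G(\Z)$.

If the coset $gG(\Z_r)$ is fixed, then $g^{-1}\theta g$ is a standard
element of $G(\Z_r)\theta$. So the coset contains an element commuting
with $\theta$. If $G(\Z)g\in Y_G$ is fixed, then $g\theta g^{-1}$ is
the reduction of a standard element of $G(\Z)\theta$, and we conclude
in the same way.
\end{Proof}

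For $F\in\cH_G$, let $F|_H\in\cH_H$ be the restriction of the function
$F$. The computation in the next proof is that of \cite{TV}, in our
special case.

\begin{lemma}\label{proj}
Let $\xi$ be a system for $H$. There is a $\theta$-invariant
$F\in\cH_G$ such that, as $n\to\infty$, the $3^n$-th powers of $F$,
$b(F)$ and $F|_H$ converge $3$-adically to the projections onto
$P_{G,\iota\xi}$, $P_{H,\xi}$ and $P_{H,\tau\xi}$ respectively.
\end{lemma}
\begin{Proof}
Let $f\in\cH_G$ and put $F=f\cdot\theta f\cdot\theta^2f$. We claim that
for every system $\xi'$ for~$H$,
\begin{equation}\label{cube}
\xi'(b(F))=(\iota\xi')(f)^3=(\tau\xi')(F|_H).
\end{equation}
The first equality is clear. For the second, consider a prime $r$ and
$\lambda\in\Lambda$. (If $F$ involves several primes, take the product
over all of them.) The coefficient of $e^\lambda$ in $\hat F$ is
$$r^{-\langle\rho_G,\lambda\rangle}
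\sum_{u\in N(\Q_r)/N(\Z_r)}F(\lambda(r)u),$$
where $N$ is the maximal unipotent subgroup in the pinning and $\rho_G$
is half the sum of the positive roots. The automorphism $\theta$
permutes the terms. Since $N(\Z_r)$ is a pro-$r$ group, the fixed
cosets are those which meet $H$. Also
$\langle\rho_G-\rho_H,\lambda\rangle$ is even, being $0$ for $\beta$
and $2$ for $\beta'$, and $r^2\equiv1\pmod3$. Thus, modulo $3$, the
Satake transform of $F|_H$ is the part of $\hat F$ supported on
$\Lambda$.

If $\hat f=\sum c_\lambda e^\lambda$, then
$\hat F=\sum c_\lambda c_{\lambda'}c_{\lambda''}
e^{\lambda+\theta\lambda'+\theta^2\lambda''}$. The triples whose
exponent lies in $\Lambda$ are permuted cyclically without changing the
corresponding term. By (\ref{lattice}) we get
$$\widehat{F|_H}\equiv\sum c_\lambda^3\,e^{\tau\nu\lambda}\pmod 3 .$$
Applying $\tau\xi'$ and using $\tau^2=3$ gives (\ref{cube}).

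Consider the finite set consisting of the systems which occur in $P_G$,
together with the $\iota\xi'$ for which $\xi'$ or $\tau\xi'$ occurs in
$P_H$. Choose $f$ so that $(\iota\xi)(f)=1$, while $f$ vanishes on the
other members of this set. By (\ref{cube}) and Lemma~\ref{inj}, each of
the three operators is then unipotent modulo $\fm$ on the summand named
in the lemma, and nilpotent modulo $\fm$ on the other summands.
\end{Proof}

\begin{proposition}\label{smith}
For every $\chi\neq1$ and every $\xi$, we have
$\widetilde m_\chi(\xi)=m_\chi(\tau\xi)$.
\end{proposition}
\begin{Proof}
We use the Brauer quotient (cf.~\cite{Broue}) of an
$\cO[\langle\theta\rangle]$-module $M$,
$$\Br(M)=M^\theta\big/\big(\fm M^\theta+(1+\theta+\theta^2)M\big).$$
By Lemma~\ref{fixed}, restriction of functions identifies $\Br(P_G)$
with $P_H/\fm P_H$. Let $F$ be as in Lemma~\ref{proj}. For
$\phi\in P_G^\theta$ and $y\in Y_H$, the terms of
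$(F\phi)(y)=\sum_gF(g)\phi(yg)$ are permuted by $\theta$. By
Lemma~\ref{fixed} again, $F$ therefore acts on $\Br(P_G)$ as $F|_H$.
Passing to the limit gives an isomorphism of $\sH$-modules
$$\Br(P_{G,\iota\xi})\cong P_{H,\tau\xi}/\fm P_{H,\tau\xi}.$$

By the Krull--Schmidt theorem, a direct summand of the permutation
module $P_G$ for $\langle\theta\rangle$ has the form
$\cO^i\oplus\cO[\langle\theta\rangle]^j$. The trace of $\theta$ on it
is $i$, which is also the dimension of its Brauer quotient. Apply this
to the eigenspaces in $P_{G,\iota\xi}$ of an element $h\in\sH$ of order
prime to $3$. We obtain the equality
$$\tr(h\theta\mid P_{G,\iota\xi})=\tr(h\mid P_{H,\tau\xi})$$
in $\cO$. Since $\theta$ has $|\sG|/|\sH|$ conjugates, Lemma~\ref{Phi}
now gives
$$\widetilde m_\chi(\xi)=\frac1{|\sH|}\sum_{h}\sigma_\chi(h)
\tr(h\mid P_{H,\tau\xi}),$$
where $h$ runs over the elements of order prime to $3$. As
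$\sigma_\chi$ vanishes on the other elements, this is
$m_\chi(\tau\xi)$.
\end{Proof}

\subsection{}

We next attach Galois representations to our systems. The following
statement combines known results.

\begin{theorem}\label{known}
Let $\pi$ be an automorphic representation of $G'(\A)$ such that
$\pi_\infty$ has highest weight $(8,6,4,2)$. There is a continuous
representation $\rho_\pi:G_\Q\to GL_8(\overline\Q_3)$ with the
following properties.
\begin{itemize}
\item If $r\neq3$ and $\pi_r$ has a vector fixed by $G'(\Z_r)$, then
$\rho_\pi$ is unramified at $r$, and $\rho_\pi(\Frob_r)$ has the same
eigenvalues as the Satake parameter of $\pi_r$.
\item If $\pi_q|_{G'(\Z_q)}$ contains the Deligne--Lusztig
representation attached to a character of order $n$ in general
position, then the image of inertia at $q$ is cyclic of order $n$.
\end{itemize}
\end{theorem}
\begin{Proof}
By Ta\"{\i}bi's extension \cite{Taibi} of Arthur's classification
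\cite{Arthur}, $\pi$ has a parameter $\boxplus_i\,\Pi_i[d_i]$ with each
$\Pi_i$ cuspidal and self-dual. The infinitesimal character has
eigenvalues $\pm11,\pm8,\pm5,\pm2$. No two of these differ by $0$ or
$1$. Hence every $d_i$ is $1$, and every $\Pi_i$ is regular algebraic
up to a twist. Let $\rho_\pi$ be the sum of the corresponding twists of
the Galois representations given by \cite[Theorem~2.1.1]{BLGGT}. At
every prime $r\neq3$, its Frobenius semisimple Weil--Deligne
representation is the Langlands parameter of $\pi_r$, composed with
$SO_8\subset GL_8$. This gives the first property.

Lanard \cite[Introduction]{Lanard} shows that, for an unramified
classical group in odd residue characteristic, the parameter of a depth
zero representation containing a Deligne--Lusztig representation is
tame, and is given on inertia by the dual semisimple element. Here this
element has order $n$ and is regular. The monodromy operator is a
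nilpotent element of $\mathfrak{so}_8$ commuting with it, and so is
zero.
\end{Proof}

The results on which \cite{Arthur} was originally conditional have now
been supplied; see \cite{AGIKMS} and \cite{HD}.

\begin{proposition}\label{galois}
Let $\chi$ have order $n>1$, and suppose that $m_\chi(\tau\xi)>0$. Then
there is a continuous semisimple representation $\rho:G_\Q\to GL_8(k)$,
unramified outside $\{3,q,\infty\}$, such that
\begin{itemize}
\item for $r\nmid6q$, the eigenvalues of $\rho(\Frob_r)$ are, up to a
common sign, $1$, $1$ and the values of $\xi_r$ on the six short
coroots; and
\item the image of inertia at $q$ is cyclic of order $n$.
\end{itemize}
\end{proposition}
\begin{Proof}
By Proposition~\ref{smith}, $\Sigma_\chi$ occurs in
$P_{G,\iota\xi}\otimes\C$. Let $T'$ be the image of $T$ in $G'$. The
map $\sT\to T'(\F_q)$ is an isomorphism on odd parts, so we may regard
$\chi$ as a character of $T'(\F_q)$ of order $n$. The representation
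$\Sigma'=R_{T'}^{G'}(\chi)$ pulls back to $\Sigma_\chi$. Since $G(\Z)$
maps onto $G'(\Z)$, these two groups have the same invariants in
$\Sigma'$. So pull-back of functions gives an isomorphism
$$\mathrm{Hom}_{G'(\F_q)}(\Sigma',P_{G'}\otimes\C)\cong
\mathrm{Hom}_{\sG}(\Sigma_\chi,P_G\otimes\C).$$
It is compatible with the inclusion $\cH_G\to\cH_{G'}$, which is dual
to $SO_8\to SO_8/\{\pm1\}$. Hence some system $\eta$ for $G'$ extending
$\iota\xi$ occurs in the space of forms of type $\Sigma'$ at $q$.

Shrink the level at $3$ to the principal congruence subgroup. This
subgroup is torsion free, so that forming spaces of forms commutes with
reduction modulo $\fm$. It also acts trivially on the reduction of the
algebraic representation of highest weight $(8,6,4,2)$. Thus $\eta$
occurs modulo $\fm$ in this weight, with the same type at $q$. By the
Deligne--Serre lifting lemma it comes from a representation $\pi$ as in
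Theorem~\ref{known}, spherical outside $3q$ and containing $\Sigma'$ at
$q$. We let $\rho$ be the semisimplified reduction of $\rho_\pi$. The
order of inertia at $q$ is unchanged because $3\nmid n$.
\end{Proof}

\begin{corollary}\label{disjoint}
If $\chi$ and $\chi'$ are non-trivial and have different orders, then
$m_\chi(\xi)\,m_{\chi'}(\xi)=0$ for every $\xi$.
\end{corollary}
\begin{Proof}
By Lemma~\ref{inj} we may write the system as $\tau\xi$. In
Proposition~\ref{galois}, the semisimplification of $\rho\otimes\rho$
depends only on $\xi$. As $n$ is prime to $6$, the image of inertia at
$q$ in this representation still has order $n$.
\end{Proof}

\subsection{}

We now compute the trace of triality a second time, by the trace
formula. Our test function at $q$ will be supported on regular elements
of the Coxeter torus, which makes the comparison a short one.

Let $\fc=S_0/W_H$. There are conjugation invariant morphisms
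$$H\longrightarrow\fc\longleftarrow G\theta$$
over $\Z[1/3]$. On the split forms, they send $x\in S_0$ to its class,
and $y\theta\in T_0\theta$ to the class of $\nu(y)$; see
\cite{Springer} and \cite[Chapter~3]{KS}. The second map is the norm
correspondence for the endoscopic group of $G\theta$ whose dual group
is $\widehat G^{\,\theta}$. The roots of $H$ pull back under $\nu$ to
the sums of the $\theta$-orbits of roots of $G$.

Let $c$ be a regular point of $\fc$ over a field of characteristic
different from $3$. The fibres of $H$ and $G\theta$ over $c$ are
homogeneous under $H$ and $G$. Their stabilizers $I_c$ and
$\widetilde I_c$ are twists of $S_0$ by $W_H$, and $\tau$ defines an
isogeny $\widetilde I_c\to I_c$ of degree $3$. Over a local field we
give these tori Haar measures for which the isogeny locally preserves
volume. We give $G(\Z_r)$, $H(\Z_r)$, $G(\R)$ and $H(\R)$ volume one.
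For a function $\varphi$ on $G(\Q_v)\theta$ or on $H(\Q_v)$, let
$\mathcal S_c(\varphi)$ be the sum of its orbital integrals over the
rational conjugacy classes above~$c$.

\begin{theorem}\label{FL}
For every prime $r$ there is a constant $C_r>0$ with the following
property. If $f$ is a spherical function on $G(\Q_r)$, and $f\theta$
denotes the function $g\theta\mapsto f(g)$, then
$$\mathcal S_c(f\theta)=C_r\,\mathcal S_c(b(f))$$
for all regular $c\in\fc(\Q_r)$.
\end{theorem}
This is the twisted fundamental lemma, which rests on work of Ng\^o and
Waldspurger, in the form proved by Lemaire, M\oe glin and Waldspurger
\cite{LMW}. Two comments are in order. First, our endoscopic datum has
$s=1$, so its transfer factor is constant, and the Weyl discriminants
on the two sides agree up to a constant. The constant $C_r$ is positive
because both sides are non-negative when $f$ is the unit. Second, the
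primes $2$ and $3$ are allowed. The residue characteristic is
restricted in \cite{LMW} only through the elliptic unramified
endoscopic data whose group is a torus, and in type $D_4$ there are
none (see \S\S1.3, 1.7 and 1.8 of the arXiv version).

One case can be computed directly. Suppose that $r\neq3$ and that
$c\in\fc(\Z_r)$ has regular reduction. Both fibres over $c$ are then
smooth homogeneous $\Z_r$-schemes whose stabilizers are tori. By Lang's
theorem and Hensel's lemma, their $\Z_r$-points form single orbits
under $G(\Z_r)$ and $H(\Z_r)$. Hence
\begin{equation}\label{unit}
\mathcal S_c(1_{G(\Z_r)\theta})=\frac1{\vol\widetilde I_c(\Z_r)}
=\frac1{\vol I_c(\Z_r)}=\mathcal S_c(1_{H(\Z_r)}).
\end{equation}
The middle equality holds because the isogeny is \'etale, and isogenous
tori over $\F_r$ have the same number of points. In particular $C_r=1$
for almost all $r$.

\begin{proposition}\label{trace}
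There is a constant $C>0$ such that for all non-trivial $\chi,\chi'$
and all $\xi$,
$$\widetilde m_{\chi^{q+1}}(\xi)-\widetilde m_{\chi'^{\,q+1}}(\xi)
=C\,\big(m_\chi(\xi)-m_{\chi'}(\xi)\big).$$
\end{proposition}
\begin{Proof}
Put $\sigma=\sigma_\chi-\sigma_{\chi'}$, and let $\Phi$ be the
restriction of $\Phi_{\chi^{q+1}}-\Phi_{\chi'^{\,q+1}}$ to $\sG\theta$.
The function $\sigma$ vanishes on unipotent elements. So it is the
pull-back of a function $\phi$ on $\fc(\F_q)$, supported on the classes
of the non-trivial elements of $\sS$. By Lemma~\ref{Phi} and
(\ref{sigma}), the function $\Phi$ is supported on the conjugates of
the $x\theta$ with $1\neq x\in\sS$, and
$\Phi(x\theta)=\sigma(x^{q+1})$. By (\ref{coxeter}), the image of
$x\theta$ in $\fc$ is the class of $x^{q+1}$. Moreover
$x\mapsto x^{q+1}$ is bijective on $\sS$, and the $\F_q$-points of a
regular fibre form one conjugacy class. Hence $\Phi$ is the pull-back
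of the same function $\phi$.

We claim that there is a constant $C>0$ such that for all $f\in\cH_G$,
\begin{equation}\label{TF}
\frac1{|\sG|}\sum_{\delta\in\sG\theta}\Phi(\delta)\tr(f\delta\mid P_G)
=\frac C{|\sH|}\sum_{h\in\sH}\sigma(h)\tr(b(f)h\mid P_H).
\end{equation}
We may assume that $f=\prod f_r$, with $f_2$ and $f_3$ the units. Let
$\varphi=\prod\varphi_v$ be the function on $G(\A)\theta$ with
$\varphi_\infty=1$, with $\varphi_r=f_r\theta$ for $r\neq q$, and with
$\varphi_q$ the inflation of $\Phi$ to $G(\Z_q)\theta$, extended by
zero. The left side of (\ref{TF}) is the trace of $\varphi$ on
functions on the compact space $G(\Q)\backslash G(\A)$, namely
$$\int_{G(\Q)\backslash G(\A)}\sum_{\delta\in G(\Q)\theta}
\varphi(g^{-1}\delta g)\,dg .$$
Group the $\delta$ according to their image $c\in\fc(\Q)$. Only those
$c$ contribute which are integral at $q$ and reduce into the support of
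$\phi$. Such a $c$ is regular. Write $I=\widetilde I_c$, and give
$I(\A)$ the Tamagawa measure.

Frobenius at $q$ acts on the cocharacters of $I$ as a Coxeter element.
By (\ref{coxeter}), the torus $I$ is anisotropic at $q$, and the Galois
coinvariants of its cocharacter lattice vanish. This has three
consequences.
\begin{itemize}
\item The fibre over $c$ satisfies the Hasse principle. This is true
of any homogeneous space of a simply connected semisimple group whose
stabilizer is a torus anisotropic at some place \cite[\S7]{Borovoi}.
\item By Tate--Nakayama duality, the map
$H^1(\Q,I)\to\bigoplus_vH^1(\Q_v,I)$ is surjective. Let $e$ be the
order of its kernel. By the Hasse principle for $G$, every
$G(\A)$-orbit of adelic points of the fibre contains exactly $e$ orbits
of rational points.
\item By Ono's formula, $I(\Q)\backslash I(\A)$ has volume $1/e$.
\end{itemize}
(See \cite{PR} for the results used in the last two.) It follows that
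the contribution of $c$ is $\prod_v\mathcal S_c(\varphi_v)$.

The same argument applies to $H$, with the test function $\varphi'$
made from $1$, the $b(f_r)$ and $\sigma$. The Tamagawa measures of
$I_c$ and $\widetilde I_c$ can be formed from an invariant differential
form and its pull-back, with the same convergence factors. So their
local components match in the sense fixed above. It remains to compare
the local terms.

At $r\neq q$ we use Theorem~\ref{FL}. At $q$ the two terms are equal by
(\ref{unit}), since both test functions come from $\phi$. At infinity,
let $S_\infty$ be a maximal torus of the compact group $H(\R)$. Every
element of $H(\R)$ is conjugate into $S_\infty$, and every element of
$G(\R)\theta$ is conjugate into $S_\infty\theta$. As $\tau$ is
surjective on $S_\infty$, the two fibres have real points for the same
values of $c$. By compactness the real points of each form one orbit,
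and so
$$\mathcal S_c(\varphi_\infty)=\frac1{\vol\widetilde I_c(\R)}
=\frac1{3\vol I_c(\R)}=\frac13\,\mathcal S_c(\varphi'_\infty).$$
This proves (\ref{TF}) with $C=\frac13\prod_{r\neq q}C_r$.

Finally, read (\ref{TF}) in $\overline\Q_3$, take $f=F^{3^n}$ with $F$
as in Lemma~\ref{proj}, and let $n\to\infty$.
\end{Proof}

\medskip\noindent{\em Proof of Theorem~\ref{sym}.}
Let $\chi'$ be a faithful character of $\sS$. Propositions~\ref{smith}
and~\ref{trace} give
$$m_{\chi^{q+1}}(\tau\xi)-m_{\chi'^{\,q+1}}(\tau\xi)
=C\,m_\chi(\xi)-C\,m_{\chi'}(\xi).$$
All four terms are non-negative. Raising to the power $q+1$ does not
change the order of a character, so by Corollary~\ref{disjoint} at most
one term on each side is non-zero. Taking positive parts, we get
$m_{\chi^{q+1}}(\tau\xi)=C\,m_\chi(\xi)$. Summing over $\xi$ and using
Lemma~\ref{odd} shows that $C=1$.
\hfill$\square$

\begin{remark}
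Since $(q+1)^2\equiv3q\pmod{q^2-q+1}$, two applications of
Theorem~\ref{sym} give $m_{\chi^3}(\xi^3)=m_\chi(\xi)$. This much also
follows by applying Frobenius to the coefficients. The theorem supplies
a square root of that symmetry.
\end{remark}

\section{Proof of the main theorem}

We shall use the following theorem of Larsen and Pink
\cite[Theorem~0.2]{LP}. There is a constant $d_0$ such that every
finite subgroup $\Gamma$ of $GL_8(k)$ has normal subgroups
$\Gamma_3\subset\Gamma_2\subset\Gamma_1$ for which
\begin{itemize}
\item $[\Gamma:\Gamma_1]\leq d_0$;
\item $\Gamma_1/\Gamma_2$ is a direct product, possibly empty, of
simple groups of Lie type in characteristic $3$; and
\item $\Gamma_2/\Gamma_3$ is abelian of order prime to $3$, and
$\Gamma_3$ is a $3$-group.
\end{itemize}
Put $d=8!\,d_0$. Let $M$ be the compositum of all Galois extensions of
$\Q$ of degree at most $d$ which are unramified outside $\{3,\infty\}$.
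It is a number field by Hermite's theorem, and it contains $\sqrt{-3}$.

Let $t>d$ be a prime with $t\equiv7\pmod{12}$. Let $q>t$ be any prime
which splits completely in $M$, has order $6$ modulo $t$, and satisfies
$$q\equiv1\pmod 7,\qquad q\equiv5\pmod 8 .$$
These four conditions concern fields ramified at different primes, so
they hold for a set of $q$ of positive density. Assumption~\ref{ass} is
satisfied, and $t$ is a proper divisor of $q^2-q+1$. Fix a character
$\chi$ of $\sS$ of order $t$.

\subsection*{A system fixed by an odd power of $\tau$}

The integer $j=(t-1)/6$ is odd. Modulo $t$, the number $(q+1)^j$ is a
sixth root of unity, and hence a power of $q$. Applying
Theorem~\ref{sym} $j$ times, we find that
$$m_\chi(\tau^j\xi)=m_\chi(\xi)$$
for all $\xi$. So $\tau^j$ permutes the finite support of $m_\chi$, and
$m_\chi$ is constant on its orbits. By Lemma~\ref{odd}, some orbit has
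odd length. Write a member of this orbit as $\tau\xi$. Then
$m_\chi(\tau\xi)>0$, and $\xi$ is fixed by an odd power of $\tau$.

We claim that \emph{no $\xi_r$ has order exactly $4$.} Suppose
otherwise, and regard $\xi_r$ as a surjection $\Lambda\to\Z/4$. Take
three short coroots with sum zero. Up to order and a common sign, the
values of $\xi_r$ on them are $(0,1,-1)$ or $(2,1,1)$. The long coroots
are the differences of these three. So $\xi_r$ kills a short coroot or
a long coroot, but not both. These two types are preserved by $W_H$.
They are exchanged by $\tau$, which preserves the order of $\xi_r$ and
maps the short coroots onto the long ones. Hence no odd power of $\tau$
can fix the class of $\xi_r$, a contradiction.

\subsection*{The image of the Galois representation}

Let $\rho$ be the representation attached to $\xi$ by
Proposition~\ref{galois}, and let $\Gamma$ be its image. The image of
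$\Gamma$ in $PGL_8(k)$ has no element of order $4$. Indeed, by
Chebotarev's theorem such an element would come from some
$\rho(\Frob_r)$ with $r\nmid6q$. This matrix would be semisimple, and
its eigenvalues show that $\xi_r$ would have order $4$.

Apply the theorem of Larsen and Pink to $\Gamma$. Since $\rho$ is
semisimple, the normal $3$-subgroup $\Gamma_3$ is trivial. Let
$\Gamma_0$ be the centralizer of $\Gamma_2$ in $\Gamma_1$. It is normal
in $\Gamma$. Its index is at most $d$, because $\Gamma_1/\Gamma_0$
faithfully permutes the characters of $\Gamma_2$ occurring in $k^8$.
As $t>d$, the field cut out by $\Gamma/\Gamma_0$ is unramified at $q$,
and so lies in $M$. Thus $\Gamma_0$ contains the decomposition group at
$q$. In particular it contains a generator $s$ of inertia, which has
order $t$ and is conjugate to $s^q$ in $\Gamma_0$.

Let $U\subset k^8$ be an irreducible $\Gamma_0$-submodule on which $s$
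is not trivial. The set of eigenvalues of $s$ on $U$ is stable under
$q$-th powers, so it has at least six elements. Hence $\dim U\geq6$,
and $U$ is the only irreducible submodule of this dimension. It is
therefore stable under $\Gamma$. Let $R\subset\overline\Gamma$ be the
images of $\Gamma_0$ and $\Gamma$ in $PGL(U)$. The image of $s$ in $R$
has order $t$. Since $\overline\Gamma$ is a quotient of the image of
$\Gamma$ in $PGL_8(k)$, it has no element of order $4$.

The central subgroup $\Gamma_2$ of $\Gamma_0$ acts on $U$ by scalars.
So $R$ is a product of simple groups $R_i$ of Lie type in
characteristic $3$, and $U$ is a tensor product of faithful irreducible
projective representations $U_i$ of the $R_i$. Some component of $s$,
say the one in $R_1$, has order $t$. As $t>8$, it has a unique lift to
$SL(U_1)$ of order $t$. This lift is conjugate to its $q$-th power, so
$\dim U_1\geq6$. There is no room for a second factor, and $R$ is
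simple.

A simple group of Lie type in characteristic $3$ contains a group
$SL_2(3^i)$, and hence an element of order $4$, unless it is
$PSL_2(3^a)$, or ${}^2G_2(3^a)$ with $a\geq3$, or the derived group of
${}^2G_2(3)$ (see \cite{GLS}). The last of these has order $504$, which
is prime to $t$. In $PSL_2(3^a)$ an element $s$ of order $t$ is
conjugate to none of its powers except $s^{\pm1}$, whereas $q$ has
order $6$ modulo $t$. We conclude that
$$R\cong{}^2G_2(3^a),\qquad a\geq3\text{ odd}.$$

It remains to see that $\overline\Gamma=R$. As $R$ is perfect and has
trivial Schur multiplier, $U$ is in a unique way a linear
representation of $R$. By Steinberg \cite[\S12]{Steinberg}, the
irreducible $k[R]$-modules are the $3^a$ pairwise non-isomorphic
modules
$$N_0\otimes N_1^{(3)}\otimes\dots\otimes N_{a-1}^{(3^{a-1})},$$
where each $N_i$ is one of three fixed modules, of dimensions $1$, $7$
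and $27$, and the superscripts denote Frobenius twists. So $U$ is a
twist of the $7$-dimensional module, and no non-trivial field
automorphism preserves its isomorphism class. Every element of
$\overline\Gamma$ therefore induces an inner automorphism of $R$.
Finally, the centralizer of $R$ in $PGL(U)$ is trivial, by Schur's
lemma and because $R$ is perfect. Hence $\overline\Gamma=R$.

The field $L$ cut out by $G_\Q\to\overline\Gamma$ has the properties
stated in Theorem~\ref{main}. The order of its Galois group is
divisible by $t$, so infinitely many Ree groups arise as $t$ varies.
\hfill$\square$

\section{Application to the exponents}

The prime $t$ gives some control over the field of definition of the
Ree group.

\begin{corollary}\label{cor}
Let $m$ be an odd positive integer. There are infinitely many odd
multiples $a$ of $m$ such that ${}^2G_2(3^a)$ is the Galois group of an
extension of $\Q$ unramified outside $3$, $\infty$ and one other prime.
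\end{corollary}
\begin{Proof}
Consider the extensions of $\Q(\mu_{3m})$ obtained by adjoining
$\sqrt{-1}$, and by adjoining $3^{1/p}$ for each prime $p$ dividing
$3m$. They are cyclic of distinct prime degrees. By Chebotarev's
theorem there are infinitely many primes $t$ such that
$t\equiv1\pmod{3m}$, $t\equiv3\pmod4$, and $3$ is not a $p$-th power
modulo $t$ for any $p\mid3m$. Then $t\equiv7\pmod{12}$, and the order
of $3$ modulo $t$ is divisible by $3m$.

Apply Theorem~\ref{main} to a large such $t$. Since $t$ divides
$(3^{3a}+1)(3^a-1)$, the order of $3$ modulo $t$ divides $6a$. Hence
$m$ divides $a$. Moreover $a$ tends to infinity with $t$.
\end{Proof}

\begin{remark}
The parity argument gives an orbit of odd length but does not say what
the length is. For this reason it does not identify any particular
exponent $a$. Nor does it give regular extensions of $\Q(T)$.
\end{remark}

\end{document}
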